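\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\rs}{\mathsf{r}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title[One spectrum determines the potential]{One spectrum determines the potential of a non-local Schr\"odinger operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in a generic smooth strictly convex domain of $\bR^d$, $d\ge2$, the Dirichlet eigenvalues of $(-\Delta)^{\alpha/2}+V$ determine $V$. This holds for every $0<\alpha<2$ and every smooth compactly supported potential. No symmetry, analyticity, smallness or genericity is required of $V$, and no data on the eigenfunctions are used.
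\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A large literature asks how much of a potential $V$ can be read from the trace of its heat semigroup. For $-\Delta+V$, the small time expansions of van den Berg \cite{vdB} and of Ba\~nuelos and S\'a Barreto \cite{BS} give $\int V$, $\int V^2$ and a sequence of further integrals. Such invariants lead to compactness theorems for isospectral potentials, see Br\"uning \cite{Bru} and Donnelly \cite{Don}, but not to uniqueness. On an interval uniqueness fails. The square integrable potentials with a given Dirichlet spectrum form an infinite dimensional manifold \cite{PT}, and Borg's theorem \cite{Borg} needs a second spectrum. In higher dimensions, the theorem of Nachman, Sylvester and Uhlmann \cite{NSU} needs the normal derivatives of the eigenfunctions. The model result which uses eigenvalues alone is that of Guillemin and Kazhdan \cite{GK} for closed negatively curved surfaces with simple length spectrum, and it depends on the density of closed geodesics. We know of no Euclidean domain in which the Dirichlet spectrum of $-\Delta+V$ has been shown to determine all smooth compactly supported $V$. The survey of Datchev and Hezari \cite{DH} has further references.

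When Brownian motion is replaced by a symmetric stable process, the first two heat invariants of the potential were found by Ba\~nuelos and Y{\i}ld{\i}r{\i}m Yolcu \cite{BY} and further ones by Acu\~na Valverde \cite{AV}. For the Dirichlet problem without a potential there are the two-term asymptotics of Ba\~nuelos and Kulczycki \cite{BK}, Frank and Geisinger \cite{FG} and Ivrii \cite{Iv}, the last of which uses the billiard flow. On the inverse side, Ghosh, Salo and Uhlmann \cite{GSU} showed that $V$ is determined by exterior measurements of the solutions of the equation. In this paper we show that, in a generic convex domain, the eigenvalues alone suffice. Equivalently, the heat trace determines the potential itself.

The reason is that a wave which meets the boundary at a right angle can jump, and leave at a right angle from any other boundary point. Closed paths with such jumps contribute to the trace. On an interval the effect of one jump is visible in the alternating term of Zhang's eigenvalue asymptotics \cite{Zh}. A jump from $x$ to $y$ may also pause at an interior point, and this brings in the integral of $V$ against the product of the jump densities from $x$ and from $y$. We recover these integrals for enough pairs $(x,y)$ to determine $V$. The billiard paths we use need not be dense, and they need not meet the support of $V$.

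Several ideas come from earlier work. The factorization of the symbol in \S\ref{s:red} is in the spirit of Kwa\'snicki's analysis of the half-line \cite{Kw}. The trace formula of \S\ref{s:trace} follows the multiple reflection method of Balian and Bloch \cite{BB} and the monodromy method of Sj\"ostrand and Zworski \cite{SZ}. The corresponding formula for the Laplacian is due to Guillemin and Melrose \cite{GM}. The last step of the proof is the uniqueness theorem for Riesz potentials, as in \cite{GSU}. Generic properties of periodic billiard paths of the kind needed in \S\ref{s:gen} go back to Petkov and Stoyanov \cite{PS}, the use of transcendence degrees of jets is taken from Le Gal \cite{LG}, and hyperbolic sets in generic convex billiards are constructed in \cite{BDLGT}.

\section{Killed stable processes, statement of results}

Let $d\ge2$, $0<\alpha<2$, and put $s=\alpha/2$, $p=d+\alpha$. The symmetric $\alpha$-stable process in $\bR^d$ has generator $-(-\Delta)^s$ and jump density $\mathcal A\,k(x,y)$, where $\mathcal A=\mathcal A_{d,\alpha}>0$ and
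$$k(x,y)=|x-y|^{-p}.$$
By a \emph{smooth strictly convex domain} we mean a bounded convex domain $\Omega$ whose boundary $\Gamma$ is $C^\infty$ and has positive principal curvatures. With the $C^\infty$ topology these domains form a Baire space. The outer unit normal is denoted by $\nu$.

The process killed on leaving $\Omega$ has generator $-H_0$, where $H_0$ is the operator of the form $\|(-\Delta)^{s/2}u\|_2^2$ on
$$\widetilde H^s=\{u\in H^s(\bR^d): u=0\text{ a.e. outside }\Omega\}.$$
For real $V\in C_c^\infty(\Omega)$ let $H_V=H_0+V$, with eigenvalues $E_1(V)\le E_2(V)\le\cdots$. By \cite{BG}, $E_j(V)\sim c\,j^{\alpha/d}$. When $E_j(V)>0$ we write $\mu_j(V)=E_j(V)^{1/\alpha}$.

A \emph{normal chord} is a billiard path $x_0,x_1,\dots,x_n$ in $\Omega$, $n\ge1$, which is perpendicular to $\Gamma$ at $x_0$ and $x_n$ and at no vertex in between. We identify it with its reversal, call $x_0,x_n$ its \emph{feet}, and write $|\gamma|$ for the length of the chord $\gamma$. A foot determines the chord, so different chords have no common foot. The two feet of a chord are distinct, since otherwise the chord would be its own reversal and would have a normal reflection in the middle.

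A \emph{M\"obius field} is a vector field $Z(x)=c+Mx+tx+2(v\cdot x)x-|x|^2v$, with $c,v\in\bR^d$, $t\in\bR$ and $M$ skew-symmetric. These fields form a space of dimension $n_0=(d+1)(d+2)/2$. With $\psi_Z(x)=t/2+v\cdot x$ they satisfy
\begin{equation}\label{mobius}
(Z(x)-Z(y))\cdot(x-y)=(\psi_Z(x)+\psi_Z(y))\,|x-y|^2 .
\end{equation}

We call $\Omega$ \emph{admissible} if the following conditions hold. They do not involve $\alpha$.
\begin{itemize}
\item[(A1)] Every normal chord is a nondegenerate critical point of the function $\sum|x_i-x_{i-1}|$ on $\Gamma^{n+1}$.
\item[(A2)] The lengths of the normal chords and of the unoriented primitive periodic billiard paths without normal reflections are linearly independent over $\mathbb Q$.
\item[(A3)] No nonzero M\"obius field is tangent to $\Gamma$ at the feet of $n_0$ different normal chords.
\item[(A4)] There are a point $x_*\in\Gamma$ and a sequence $X\subset\Gamma\setminus\{x_*\}$ converging to it with two properties. Any two distinct points of $X$ can be approximated by the two feet of a normal chord. A function which is real analytic near $x_*$ in $\bR^d$, and vanishes at all but finitely many points of $X$, vanishes near $x_*$.
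\end{itemize}

We have the following two theorems.

\begin{theorem}\label{theorem1}
Let $\Omega\subset\bR^d$, $d\ge2$, be admissible, let $0<\alpha<2$, and let $V,V'\in C_c^\infty(\Omega)$ be real. If
\begin{equation}\label{hyp}
E_j(V)-E_j(V')=O(j^{-6})\qquad\text{as }j\to\infty,
\end{equation}
then $V=V'$. In particular, the spectrum of $H_V$ determines $V$.
\end{theorem}

\begin{theorem}\label{theorem2}
For every $d\ge2$, the admissible domains contain a dense $G_\delta$ subset of the space of smooth strictly convex domains.
\end{theorem}

The trace difference $\Tr(e^{-tH_V}-e^{-tH_0})$ is analytic in $t>0$ and determines the eigenvalues of $H_V$. Thus in an admissible domain its values on any interval of times determine $V$. Some condition on $\Omega$ is needed, since composing $V$ with a symmetry of $\Omega$ does not change the spectrum.

In \S\ref{s:red} we reduce the equation to a boundary problem for the Laplacian, and in \S\ref{s:trace} we derive a trace formula from it. Theorems \ref{theorem1} and \ref{theorem2} are proved in \S\ref{s:one} and \S\ref{s:gen}.

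\section{Reduction to a boundary problem for the Laplacian}\label{s:red}

The spectral parameter will be $z^\alpha$, with $z$ in a sector $\Sigma=\{|\arg z|<\epsilon_0,\ |z|>1/\epsilon_0\}$ and $\epsilon_0$ small. We set $\lambda=\operatorname{Re}z$ and $h=1/\lambda$. Pairings $(\cdot,\cdot)$ are bilinear, $B^T$ is the transpose of $B$, and $B$ is called symmetric if $B^T=B$. The Sobolev norms of $H^r_h$ are formed with $h\nabla$.

A function is $\cO(h^\beta)$ if it is $O(h^\beta)$ locally uniformly, together with all its derivatives in the space variables and in $\log\lambda$. We write $\cO(h^{\beta+})$ if this holds for some exponent larger than $\beta$, and $\cO(h^{\beta-})$ if it holds for every smaller one. By interpolation, a function which is $\cO(h^{-C})$ for some $C$, and is $O(h^\beta)$ in one fixed negative Sobolev norm, is $\cO(h^{\beta-})$.

Let $\cS^r$ be the class of families of pseudodifferential operators whose local symbols satisfy
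$$|(\lambda\partial_\lambda)^l\partial_x^\beta\partial_\eta^{\beta'}\mathfrak b(x,\eta)|\le C\langle\eta\rangle^{-|\beta'|}\langle h\eta\rangle^r .$$
These operators preserve functions which are $\cO(1)$, and their kernels are $\cO(1)$ off the diagonal. Away from $\xi=h\eta=0$ they are ordinary semiclassical pseudodifferential operators.

We use the commutator test of Coifman and Meyer \cite{CM} in the following form. A family $B$ is in $\cS^r$ if and only if all iterated commutators of $(\lambda\partial_\lambda)^lB$ with smooth vector fields are uniformly bounded from $H_h^{r/2}$ to $H_h^{-r/2}$. For the sufficiency, note that such an operator bound gives the local symbol an $H^{-1}_x$ norm at most $C\langle h\eta\rangle^r$ when $|r|\le1$, which is the only case we need. Commuting with $\partial_j$ and $x_i\partial_j$ acts on symbols as $\partial_{x_j}$ and $x_i\partial_{x_j}-\eta_j\partial_{\eta_i}$, so the symbol estimates follow by Sobolev embedding. In particular, if $B\in\cS^r$ has a uniformly bounded inverse between these spaces, then $B^{-1}\in\cS^{-r}$.

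By Cauchy's formula, for $\tau\notin(-\infty,0]$,
$$g(\tau):=\frac{s}{\tau^s-1}-\frac1{\tau-1}=\frac s\pi\int_0^\infty\frac{t^s\sin\pi s}{|t^se^{i\pi s}-1|^2}\,\frac{dt}{t+\tau}.$$
Hence $g$ has no zeros and $1/g$ is a Bernstein function \cite[Theorem 7.3]{SSV}. Put $b_0=1/(1-s)$. Then $1/g(\tau)\sim\tau^s/s$ at infinity, and
$$1/g(\tau)=b_0+sb_0^2\tau^s+O(|\tau|^{2s}+|\tau|)\qquad\text{near }0 .$$
Let $b_0+\mathcal L$ be the Fourier multiplier with symbol $1/g(|\eta|^2/z^2)$. The operator $\mathcal L$ has an even jump kernel $j_z$, which is nonnegative for real $z$. A dyadic decomposition of the symbol gives, for $y\ne0$,
\begin{equation}\label{jz}
|\partial^\beta j_z(y)|\le C_\beta h^\alpha|y|^{-p-|\beta|},\qquad
j_\lambda(y)=c_1h^\alpha|y|^{-p}+\cO(h^{\alpha+}),
\end{equation}
where $c_1=sb_0^2\mathcal A$.

Let $\mathcal H$ be the space of $w\in H^s(\bR^d)$ which are $H^1$ outside $\overline\Omega$. Traces on $\Gamma$ are taken from outside. With $\varpi=b_0-1_{\Omega^c}\ge b_0-1>0$, define on $\mathcal H$
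\begin{multline}\label{form}
\cE(w,w')=z^{-2}\int_{\Omega^c}\nabla w\cdot\nabla w'+\int\varpi\,ww'\\
+\frac12\iint(w(x)-w(y))(w'(x)-w'(y))\,j_z(x-y)\,dx\,dy .
\end{multline}
For real $z$, and hence for all $z\in\Sigma$ if $\epsilon_0$ is small, this form is uniformly bounded and coercive for the norm given by
$$\|w\|_{\mathcal H}^2=\|w\|_{H^s_h}^2+\|h\nabla w\|^2_{L^2(\Omega^c)} .$$
Let $Pf$ be the function with trace $f$ such that $\cE(Pf,w')=0$ for all $w'$ of trace zero. Let $G\varphi$ be the function of trace zero such that $\cE(G\varphi,w')=(\varphi,w')$ for the same $w'$. Define a symmetric operator $A$ on $\Gamma$ by
$$z^{-1}(Af,f')=\cE(Pf,w')\qquad\text{whenever }w'|_\Gamma=f' .$$
These operators are holomorphic in $z$. By the trace theorem $\|Pf\|_{\mathcal H}\asymp h^{1/2}\|f\|_{H_h^{1/2}}$, so $A$ is uniformly bounded and coercive on $H^{1/2}_h$.

\begin{lemma}\label{l:red}
Let $u\in\widetilde H^s$ solve $(z^{-\alpha}H_0-1)u=s\varphi$, with $\varphi\in L^2(\Omega)$. Define $v$ by
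$$\hat v=\frac{\tau^s-1}{s(\tau-1)}\,\hat u,\qquad\tau=|\eta|^2/z^2,$$
and let $f=v|_\Gamma$. Then
\begin{gather*}
(-z^{-2}\Delta-1)v=\varphi\quad\text{and}\quad u=v-Pf+G\varphi\quad\text{in }\Omega,\\
z^{-1}\partial_\nu v+Af=-zP^T\varphi\quad\text{on }\Gamma .
\end{gather*}
\end{lemma}

\begin{proof}
We have $v\in H^1(\bR^d)$. Put $w=v-u$. By the definition of $g$,
$$(\tau-1)\hat v=s^{-1}(\tau^s-1)\hat u=-\hat w/g(\tau).$$
Let $v'\in H^1(\Omega)$ and $w'\in\mathcal H$ have the same trace. Extend $v'$ by $w'$ outside $\Omega$, so that $v'-w'\in\widetilde H^s$. Testing the equation against $v'-w'$ gives
$$\int_\Omega(z^{-2}\nabla v\cdot\nabla v'-vv')+\cE(w,w')=(\varphi,v'-w').$$
The choice $v'=0$ in $\Omega$ gives $w=Pf-G\varphi$. The choice $w'=P(v'|_\Gamma)$ then gives the weak form of the boundary problem.
\end{proof}

\begin{lemma}\label{l:psido}
We have $A\in\cS^1$, and $\chi G\chi\in\cS^0$ for $\chi\in C_c^\infty(\Omega)$. The kernel of $P$ is $\cO(1)$ on $\Omega\times\Gamma$.
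\end{lemma}

\begin{proof}
Let $X_1,\dots,X_n$ be compactly supported smooth vector fields on $\bR^d$ tangent to $\Gamma$, and let $\Phi_t=e^{t_1X_1}\circ\dots\circ e^{t_nX_n}$. Change variables by $\Phi_t$ in \eqref{form}. The set $\Omega$ is preserved, and the coefficients of the first two integrals depend smoothly on $t$. The jump kernel becomes $j_z(\Phi_tx-\Phi_ty)$ times Jacobians. Since $|\partial_t^\beta(\Phi_tx-\Phi_ty)|\le C|x-y|$, it follows from \eqref{jz} that all its $t$-derivatives are at most $Ch^\alpha|x-y|^{-p}$. So all $t$-derivatives of the new form are bounded on $\mathcal H$, uniformly in $z$.

By the Lax--Milgram lemma, the operators $A$, $G$, $P$ of the new form have uniformly bounded $t$-derivatives as maps $H_h^{1/2}\to H_h^{-1/2}$, $L^2\to L^2$ and $H_h^{1/2}\to L^2$. Up to Jacobians they are the conjugates of the original operators by $\Phi_t$. Differentiating at $t=0$ bounds all iterated commutators, and Cauchy's estimates bound the derivatives in $\log z$. For $P$ we use fields supported in $\Omega$, which differentiate its kernel in the first variable, and fields supported near $\Gamma$, which differentiate it in the second.
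\end{proof}

The next lemma shows that $A$ and $P$ inherit the jumps of the stable process.

\begin{lemma}\label{l:far}
There are functions $a=\cO(1)$ and $m=\cO(h^{0-})$ on $\Gamma$, bounded above and below by positive constants, such that for $z=\lambda$ and for $z=\lambda+i$,
\begin{align}
A\varphi&=a\varphi+\cO(h^{s-})&&\text{if }\varphi=\cO(1),\label{A1}\\
A(x,y)&=-c_1h^{1+\alpha}m(x)m(y)\big(k(x,y)+\cO(h^{0+})\big)&&\text{if }x\ne y,\label{A2}\\
P(x,y)&=c_1b_0^{-1}h^{1+\alpha}m(y)\big(k(x,y)+\cO(h^{0+})\big)&&\text{if }x\in\Omega.\label{A3}
\end{align}
\end{lemma}

\begin{proof}
By Taylor's formula in $z$ and Lemma \ref{l:psido} it is enough to treat $z=\lambda$. By that lemma and interpolation it is enough to prove the estimates weakly. All constants below depend on finitely many derivatives of the test functions.

\emph{Step 1.} For a bounded Lipschitz function $\chi$ put $C_\chi(w,w')=\cE(w,\chi w')-\cE(\chi w,w')$. Then
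\begin{multline*}
C_\chi(w,w')=h^2\int_{\Omega^c}\nabla\chi\cdot(w'\nabla w-w\nabla w')\\
+\frac12\iint(\chi(x)-\chi(y))\big(w(x)w'(y)-w(y)w'(x)\big)j_\lambda(x-y)\,dx\,dy .
\end{multline*}
Since $\int(1\wedge|y|^2)j_\lambda\le Ch^\alpha$, the Schwarz inequality gives
\begin{equation}\label{comm}
|C_\chi(w,w')|\le Ch^s\|w\|_{\mathcal H}\|w'\|_{\mathcal H}.
\end{equation}
Now $h([\chi,A]f,f')=C_\chi(Pf,Pf')$, so \eqref{A1} holds with $a=A1$. By coercivity $\int af^2\ge c\int f^2-O(h^s)$ for each smooth $f$. The functions $a$ are equicontinuous, so $a\ge c/2$ for small $h$.

\emph{Step 2.} Since $\cE(|w|,|w|)\le\cE(w,w)$, the operator $P$ preserves positivity. For $\varphi\in H^\infty(\bR^d)$,
\begin{equation}\label{green}
h(Af,\varphi)=\int Pf\,\big(\varpi\varphi+\mathcal L\varphi-h^21_{\Omega^c}\Delta\varphi\big)-h^2(f,\partial_\nu\varphi).
\end{equation}
Take $f\ge0$ and $\varphi=(1+|\delta x|^2)^{-d/2}$, for which $|\mathcal L\varphi|+|\Delta\varphi|\le C\delta^\alpha\varphi$. Letting $\delta\to0$ gives $\int\varpi Pf=h\int af$. Thus $\|Pf\|_1\le Ch\|f\|_1$ for all $f$, and \eqref{green} extends to all $\varphi$ which are bounded with all derivatives. For these $\varphi$ and smooth $f$, \eqref{green} and Step 1 give
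\begin{equation}\label{mass}
\int\varpi\varphi\,Pf=h\int_\Gamma a\varphi f+O(h^{1+s}).
\end{equation}
For $f\ge0$ and real $\varphi$, positivity gives the pointwise inequality
$$|\varphi Pf-P(\varphi f)|^2\le Pf\cdot\big(\varphi^2Pf-2\varphi P(\varphi f)+P(\varphi^2f)\big).$$
The last factor is nonnegative, and by \eqref{mass} its integral is $O(h^{1+s})$. Hence $\|\varphi Pf-P(\varphi f)\|_1=O(h^{1+s/2})$.

Fix $\chi_0\in C_c^\infty(\bR^d;[0,1])$ equal to one near $\overline\Omega$, and define $m$ by $\int\chi_0Pf=h\int mf$. Formula \eqref{green} with $\varphi=1-\chi_0$ gives $\int(1-\chi_0)Pf\le Ch^\alpha\int Pf$ for $f\ge0$. So $m\asymp a\asymp1$. The proof of Lemma \ref{l:psido} gives $m=\cO(h^{-1})$, and therefore $m=\cO(h^{0-})$. We conclude that, for smooth $f$,
\begin{equation}\label{layer}
\int\varphi\,Pf=h\int_\Gamma m\varphi f+O(h^{1+s/2}).
\end{equation}

Let $\varphi\in C_c^\infty(\Omega)$. Then \eqref{green} reads $b_0\int\varphi Pf=-\int Pf\,\mathcal L\varphi$. Uniformly on $\bR^d$ we have $\mathcal L\varphi=sb_0^2h^\alpha(-\Delta)^s\varphi+O(h^{\alpha+})$, and on $\Gamma$ we have $(-\Delta)^s\varphi=-\mathcal A\int k(x,\cdot)\varphi(x)\,dx$. Now \eqref{layer} gives \eqref{A3}.

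\emph{Step 3.} Let $w=Pf$. Let $\chi$ and $\tilde\chi$ be smooth, constant near infinity and zero near $\operatorname{supp}f$, with $\tilde\chi=1$ near $\operatorname{supp}\chi$. Since $\chi^2w$ has trace zero, $\cE(\chi w,\chi w)=-C_\chi(w,\chi w)$. Split the first argument on the right as $\tilde\chi w+(1-\tilde\chi)w$. We estimate the first part by \eqref{comm}. In the second only jumps of length bounded below occur, and we use \eqref{jz}. This gives
$$\|\chi w\|_{\mathcal H}\le Ch^s\|\tilde\chi w\|_{\mathcal H}+Ch^\alpha\|w\|_1 .$$
After finitely many iterations,
\begin{equation}\label{tail}
\|\chi w\|_{\mathcal H}\le Ch^{1+\alpha}.
\end{equation}

Suppose now that $f$ and $f'$ have disjoint supports, and let $w'=Pf'$. Choose compactly supported cutoffs $\phi,\phi'$ with disjoint supports, equal to one near $\operatorname{supp}f$ and $\operatorname{supp}f'$. Let $\chi$ be $0$ near $\operatorname{supp}\phi$ and $1$ near $\operatorname{supp}\phi'$. Then $h(Af,f')=C_\chi(w,w')$.

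Insert $w=\phi w+(1-\phi)w$, and likewise for $w'$. In the two mixed terms only jumps of length bounded below occur, so by \eqref{tail} they are $O(h^\alpha\cdot h\cdot h^{1+\alpha})$. By \eqref{comm} and \eqref{tail}, the term with $1-\phi$ and $1-\phi'$ is also $O(h^{2+2\alpha})$. The remaining term is
$$-\iint j_\lambda(x-y)\,(\phi w)(x)\,(\phi'w')(y)\,dx\,dy .$$
Applying \eqref{jz}, and then \eqref{layer} in each variable, we obtain \eqref{A2}.
\end{proof}

\section{A formula for the trace difference}\label{s:trace}

From now on $z=\lambda+i$, and $\equiv$ denotes equality up to $O(h^N)$ for every $N$. Fix $V,V'$, and a compact convex set $K\subset\Omega$ which contains their supports in its interior. We cut off $G$ and $P$ by a function in $C_c^\infty(\Omega)$ equal to one near $K$. For $x,y\notin K$ put
$$k_V(x,y)=\int k(x,\omega)V(\omega)k(\omega,y)\,d\omega .$$

\subsection*{The boundary system}
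Let
$$U=s^{-1}z^{-\alpha}V,\qquad L=(1+UG)^{-1},\qquad\widetilde U=LU .$$
Then $\widetilde U\in h^\alpha\cS^0$ is symmetric, its kernel is supported in $K\times K$, and it is self-adjoint for real $z$. So the imaginary part of $-\Delta-z^2+z^2\widetilde U$ is $-2\lambda+O(\lambda^{1-\alpha})$, and
$$R=(-z^{-2}\Delta-1+\widetilde U)^{-1}$$
exists on $L^2(\bR^d)$, with norm $O(1/h)$. If $\varphi=\cO(1)$ is supported in $K$, this bound justifies the asymptotic series
\begin{equation}\label{low}
R\varphi\sim-\sum_{n\ge0}(-z^{-2}\Delta+\widetilde U)^n\varphi .
\end{equation}
Hence $R\varphi=\cO(1)$, and $R\varphi\equiv0$ outside $K$.

Let $(z^{-\alpha}H_V-1)u=s\varphi_0$, with $\varphi_0$ supported in $K$. Lemma \ref{l:red} applies with $\varphi=\varphi_0-Uu$. On $K$ it gives
$$\varphi=L\varphi_0-\widetilde U(v-Pf),\qquad u=L^T(v-Pf+G\varphi_0).$$
Redefine $v$ outside $\Omega$ as the decaying solution of $(\Delta+z^2)v=0$ with trace $f$, and let $Nf$ be the exterior value of $z^{-1}\partial_\nu v$. Let $\psi$ be the interior value of $z^{-1}\partial_\nu v$ minus $Nf$, and let $\rs$ denote restriction to $\Gamma$. Then
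$$v=R(L\varphi_0+\widetilde UPf+z^{-1}\rs^T\psi).$$
Define
\begin{gather*}
\cP_1=z^{-1}R\,\rs^T,\qquad\cP_2=(1-R\widetilde U)P,\qquad\cP(\psi,f)=\cP_1\psi-\cP_2f,\\
S_V=\rs\cP_1,\qquad A_V=A+zP^T\widetilde U\cP_2,
\end{gather*}
and let $\cX$ be the map $\varphi_0\mapsto(\psi,f)$. The formulas above say that on $K$
\begin{equation}\label{res}
u=L^T(G+RL+\cP\cX)\varphi_0 .
\end{equation}
By \eqref{low}, $\rs R\widetilde UP\equiv0$, and the same holds for its transpose. So the equation $f=\rs v$ and the boundary condition of Lemma \ref{l:red} become
\begin{equation}\label{system}
\mathcal M\cX\equiv z\cP^TL,\qquad\mathcal M=\begin{pmatrix}-S_V&1\\1&N+A_V\end{pmatrix}.
\end{equation}
The operators $S_V$, $N$ and $A_V$ are symmetric.

Suppose that $V$ depends on a parameter $\theta$, and let a dot denote $\partial_\theta$. Then $\partial_\theta\widetilde U=L\dot UL^T$, and direct differentiation gives
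$$\dot S_V=-z\cP_1^TL\dot UL^T\cP_1,\qquad\dot A_V=z\cP_2^TL\dot UL^T\cP_2 .$$
The corresponding mixed terms are negligible by \eqref{low}. Therefore
\begin{equation}\label{var}
\dot{\mathcal M}\equiv z\cP^TL\dot UL^T\cP .
\end{equation}

\subsection*{Geometric optics}
For $q=(x,\xi)\in T^*\Gamma$ with $|\xi|<1$ let $\zeta(q)=(1-|\xi|^2)^{1/2}$. The ray from $x$ with direction $\xi-\zeta\nu(x)$ meets $\Gamma$ again at a point $y$. The billiard map $\mathcal B$ sends $q$ to $y$ together with the tangential part of this direction at $y$. The numbers $\nu(x)\cdot(x-y)$ and $\nu(y)\cdot(y-x)$ are comparable to $|x-y|^2$ and differ by $O(|x-y|^3)$. Hence
\begin{equation}\label{angle}
|x-y|\asymp\zeta(q),\qquad|\log\zeta(\mathcal Bq)-\log\zeta(q)|\le C|x-y| .
\end{equation}
By a \emph{path} we now mean a finite sequence of steps of $\mathcal B$ in which one may also jump, in zero time, between any two points of the zero section $\{\xi=0\}$. Rays which meet $K$ have $\zeta\ge\zeta_K$, for some $0<\zeta_K<1$. Fix $T_0>0$. By \eqref{angle} there is $\zeta_0>0$ such that a path of length at most $T_0$ which visits $\{\zeta\ge\zeta_K\}$ stays in $\{\zeta>2\zeta_0\}$. For this reason glancing rays play no role below.

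We use the standard parametrices of geometric optics for transversal rays; see \cite[\S24.2]{Ho}, \cite[Chapter 10]{Zw} and, for layer potentials, \cite{HZ}. They apply to $R$ for the following reasons. Near $\xi=0$ the operator $R^{-1}$ is inverted in $\cS^0$ by a Neumann series. Elsewhere it is a semiclassical operator whose symbol is real up to $O(h)$, and differs from that of $-z^{-2}\Delta-1$ by $\cO(h^\alpha)$. Its rays are thus $\cO(h^\alpha)$ perturbations of straight lines, and they escape without conjugate points. The conclusions hold after multiplication on the left by any microlocal cutoff supported in $\{\zeta>\zeta_0\}$, and are as follows.
\begin{itemize}
\item[(a)] $N$ is a semiclassical pseudodifferential operator with principal symbol $i\zeta$.
\item[(b)] $S_V\equiv S+F_V$. Here $S$ is a semiclassical pseudodifferential operator, independent of $V$, with principal symbol $i/(2\zeta)$. The kernel of $F_V$ is that of $S_V$ times a symmetric cutoff which vanishes near the diagonal, and
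\begin{equation}\label{FV}
F_V(x,y)\equiv h^{-(d-1)/2}e^{i\lambda\ell_V(x,y)}\mathfrak a_V(x,y).
\end{equation}
The phase $\ell_V=|x-y|+\cO(h^\alpha)$ is real, and $\mathfrak a_V=\mathfrak a_0+\cO(h^\alpha)$. The amplitude $\mathfrak a_0$ is $\cO(1)$, and is bounded away from zero where the cutoff equals one.
\end{itemize}

We now replace $N$ and $S$ by globally defined symmetric operators which agree with them on $\{\zeta>\zeta_0\}$. Their principal symbols are given by the same formulas, with $\zeta$ extended to a positive even function which is constant for large $\xi$. By the coercivity of $A$, the operators $(N+A_V)^{-1}$ and
$$Y_V=(S^{-1}+N+A_V)^{-1}$$
exist and belong to $\cS^{-1}$. Put
$$\cT=\begin{pmatrix}-S&1\\1&N+A_V\end{pmatrix},\qquad\cF=\begin{pmatrix}F_V&0\\0&0\end{pmatrix}.$$
Then $\cT^{-1}\in\cS^0$, and its upper left entry is the symmetric operator
$$J_V=-S^{-1}+S^{-1}Y_VS^{-1}=-\big(S+(N+A_V)^{-1}\big)^{-1}.$$
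It describes one encounter with the boundary. The second formula shows that it is elliptic away from $\xi=0$.

\begin{lemma}\label{l:J}
Let $\sigma=m/(a-i)$. Off the diagonal,
$$J_V(x,y)=-4c_1h^{1+\alpha}\sigma(x)\sigma(y)\,\kappa_V(x,y),$$
where
\begin{equation}\label{kappa}
\kappa_0=k+\cO(h^{0+}),\qquad\kappa_V-\kappa_0=-\mathcal A\,h^{2\alpha}\big(k_V+\cO(h^{0+})\big).
\end{equation}
Moreover, the kernel of $J_V-J_0$ is $\cO(1)$ on all of $\Gamma\times\Gamma$.
\end{lemma}

\begin{proof}
By \eqref{A3} and \eqref{low}, on all of $\Gamma\times\Gamma$,
\begin{equation}\label{AV}
(A_V-A)(x,y)=c_1\mathcal A\,h^{1+3\alpha}m(x)m(y)\big(k_V(x,y)+\cO(h^{0+})\big).
\end{equation}
Here we used $c_1^2/(sb_0^2)=c_1\mathcal A$. If $\varphi=\cO(1)$, then $S^{-1}\varphi=-2i\varphi+\cO(h)$. By \eqref{A1} we also have $Y_V^{-1}\varphi=(a-i)\varphi+\cO(h^{s-})$, and hence $Y_V\varphi=(a-i)^{-1}\varphi+\cO(h^{s-})$.

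Suppose that $Y_0(x,y)=\cO(h^\beta)$ off the diagonal, as is true for $\beta=0$. The kernel of $Y_0^{-1}Y_0$ vanishes at $x\ne y$. In this composition split the middle variable into a part near $x$, a part near $y$, and the rest. Off the diagonal $Y_0^{-1}\equiv A$. So the preceding formulas, \eqref{A2} and the symmetry of $Y_0$ give
$$(a(x)-i)Y_0(x,y)+\frac{A(x,y)}{a(y)-i}=\cO(h^{\beta+s-})+\cO(h^{1+\alpha+}).$$
This improves $\beta$, and after finitely many steps the right side is $\cO(h^{1+\alpha+})$. The formula for $\kappa_0$ follows. The other assertions follow from \eqref{AV} and
$$J_V-J_0=-S^{-1}Y_0(A_V-A)Y_VS^{-1}.\qedhere$$
\end{proof}

Let $\gamma$ be a nondegenerate normal chord with $n$ segments and length less than $T_0$. Let $e_\gamma\in\Gamma\times\Gamma$ be its pair of feet, in some order. Let $F_{V,l}$ be $F_V$ with its kernel cut off to a small neighborhood of the $l$-th segment. For $\varphi$ smooth near $e_\gamma$ define
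$$\cG_\gamma^V\varphi=-4c_1h^{1+\alpha}\iint(F_{V,n}J_V\cdots J_VF_{V,1})(y,x)\,\sigma(x)\sigma(y)\varphi(x,y)\,dx\,dy .$$
At the inner vertices $\xi\ne0$. There $J_V\equiv J_0$ acts as an elliptic semiclassical operator, and changes only the amplitude. So $\cG^V_\gamma\varphi$ is an oscillatory integral over $\Gamma^{n+1}$ with phase $\sum|x_l-x_{l-1}|+\cO(h^\alpha)$. Stationary phase, carried to relative order $h^4$, gives
\begin{equation}\label{stat}
\cG_\gamma^V\varphi=c_\gamma^V\Big\{\varphi(e_\gamma^V)+h\,(Q_\gamma^V\varphi)(e_\gamma^V)+h^2Q'_\gamma\varphi+O(h^{2+\alpha-})\Big\},
\end{equation}
where
$$|c_\gamma^V|\asymp h^{1+\alpha+(d-1)/2},\qquad e_\gamma^V=e_\gamma+O(h^\alpha).$$
Here $Q_\gamma^V$ is a second order differential operator on $\Gamma\times\Gamma$ with coefficients $\cO(h^{0-})$, and $Q^V_\gamma-Q^0_\gamma=\cO(h^{\alpha-})$. The distribution $Q'_\gamma$ has size $O(h^{0-})$ and does not depend on $V$. All bounds involve finitely many derivatives of $\varphi$.

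For a symmetric kernel $\kappa$ and pairs $e=(x,y)$, $e'=(x',y')$ put
$$\Pi[\kappa](e,e')=\kappa(x,x')\kappa(y,y')+\kappa(x,y')\kappa(y,x').$$

\begin{theorem}\label{trace}
Assume {\rm(A1)} and {\rm(A2)}. Let $\gamma\ne\gamma'$ be normal chords with $T=|\gamma|+|\gamma'|<T_0$, and set
$$\Theta^V=2\,(\cG^V_\gamma\otimes\cG^V_{\gamma'})\,\Pi[\kappa_V].$$
Let $\rho\in C_c^\infty(0,T_0)$ equal one near $T$ and have sufficiently small support, and put $\Psi_\lambda(\mu)=\int\rho(t)e^{it(\lambda+i-\mu)}t^{-1}dt$. Then, as $\lambda\to\infty$,
$$\sum_j\Psi_\lambda(\mu_j(V))-\sum_j\Psi_\lambda(\mu_j(V'))\equiv\Theta^V-\Theta^{V'} .$$
\end{theorem}

\begin{proof}
Eigenvalues below a fixed level contribute negligibly, and we remove them by a smooth cutoff. Put $W=V-V'$ and consider the potentials $V'+\theta W$, $0\le\theta\le1$. We drop the subscripts. All estimates are uniform in $\theta$.

Write $\check\rho(\mu)=\int\rho(t)e^{it\mu}dt$. For a polynomially bounded family $B(\lambda)$, cut off to large $\lambda$, let
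$$B^\rho(\lambda)=\frac1{2\pi}\int\check\rho(\lambda-\mu)B(\mu)\,d\mu .$$
This operation multiplies the time dependent operator $\int e^{-it\mu}B(\mu)\,d\mu$ by $\rho(t)$. By the wave front relation of $B$ we mean that of this operator. Under composition the relations compose and the times add. For $B\in\cS^r$ the relation lies at $t=0$, and joins a point to itself or joins two points of the zero section. For $F$ it is one step of $\mathcal B$, with $t$ the length of the step. For $R$ there is a part as for $\cS^0$, and a part which moves forward along straight rays. The perturbations of size $\cO(h^\alpha)$ in the phases do not affect these relations.

\emph{Step 1.} Let $u_j$ be real orthonormal eigenfunctions. First order perturbation theory gives
$$\partial_\theta\sum_j\Psi_\lambda(\mu_j)\equiv-i\sum_j\check\rho(\lambda+i-\mu_j)\,\alpha^{-1}\mu_j^{1-\alpha}(Wu_j,u_j).$$
Let $\chi_K\in C_c^\infty(K)$ equal one near the supports of $V$ and $V'$. Let $\Xi$ be a Fourier multiplier whose symbol is a smooth compactly supported function of $h\eta$, equal to one for $|h\eta|\le2$. By interior ellipticity, $\Xi Wu_j\equiv Wu_j$ when $|\mu_j-\lambda|\le2\lambda^{1/2}$. So the terms of the last sum are, up to negligible errors, minus the residues of
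$$\omega\mapsto\check\rho(\lambda+i-\omega)\Tr\big[\Xi W(H-\omega^\alpha)^{-1}\chi_K\big].$$

Integrate this function around a rectangle. Its horizontal sides are $\operatorname{Im}\omega=1$ and $\operatorname{Im}\omega=-M\log\lambda$. Its vertical sides are near $\lambda\pm\lambda^{1/2}$, at distance at least $\lambda^{-d-1}$ from every $\mu_j$. The vertical sides contribute negligibly. Since $\rho$ is supported in $t>0$, the lower side contributes $O(\lambda^{C-cM})$, and $M$ is arbitrary. Thus
\begin{equation}\label{step1}
\partial_\theta\sum_j\Psi_\lambda(\mu_j)\equiv-\Tr\Big[\Xi\,\big(W(H-z^\alpha)^{-1}\chi_K\big)^\rho\Big].
\end{equation}

\emph{Step 2.} By \eqref{res}, $W(H-z^\alpha)^{-1}=\dot UL^T(G+RL+\cP\cX)$ on $K$. The first two terms contribute negligibly to \eqref{step1}, since their relations do not meet the diagonal for $t>0$.

The family $\cX$ is holomorphic and polynomially bounded in $\{z\in\Sigma:\operatorname{Im}z\ge1\}$. Shifting the contour upwards shows that its relation lies in $t\ge0$. By \eqref{system},
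$$\cX=\cT^{-1}(z\cP^TL+\cF\cX+\mathcal R),$$
where $\mathcal R$ is negligible on $\{\zeta>\zeta_0\}$. The relation of $\mathcal R$ lies in $t\ge0$, because this is true of all the other terms.

Iterate this identity $n_1$ times and apply $\cP$, which on $K$ sees only $\{\zeta\ge\zeta_K\}$. By the choice of $\zeta_0$, the terms containing $\mathcal R$ are singular only for $t\ge T_0$. So is the term containing $\cX$ if $n_1$ is large, since the steps of $F$ have length bounded below. Hence in \eqref{step1} we may replace $\cX$ by
$$z\sum_{n<n_1}(\cT^{-1}\cF)^n\cT^{-1}\cP^TL .$$
The range of $\cP$ on $K$ has frequencies $|\xi|\le1$, so $\Xi$ may now be dropped. By \eqref{var}, $\dot{\mathcal M}$ is concentrated in $\{\zeta\ge\zeta_K\}$, so $\dot{\mathcal M}\equiv\dot\cT-\dot\cF$. Using \eqref{var} and the cyclicity of the trace, the right side of \eqref{step1} becomes
$$\Big(\sum_{n<n_1}\Tr\big[(\cT^{-1}\cF)^n\cT^{-1}(\dot\cF-\dot\cT)\big]\Big)^\rho\equiv\partial_\theta\Big(\sum_{n=1}^{n_1}\frac1n\Tr(JF)^n\Big)^\rho .$$
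To see the last equivalence, use $\partial_\theta(\cT^{-1}\cF)=\cT^{-1}(\dot\cF-\dot\cT\cT^{-1}\cF)$ and $\Tr(\cT^{-1}\cF)^n=\Tr(JF)^n$. The two sides then differ by one term without $\cF$ and one term with $n_1$ factors $\cF$, and neither is singular on the support of $\rho$.

\emph{Step 3.} It remains to compute the sum $\sum n^{-1}(\Tr(JF)^n)^\rho$. A closed path is either a periodic billiard path without normal reflections or a succession of normal chords. By (A2) there are four closed paths of length $T$, up to the choice of starting point. They run once through $\gamma$ and once through $\gamma'$, in either direction. By compactness, every closed path which occurs in the sum and has length in $\operatorname{supp}\rho$ is close to one of these four, if the support is small.

Split each factor $F$ into the pieces near the oriented segments of $\gamma$ and $\gamma'$, and a rest. Only the terms which follow one of the four paths are not negligible. Each path occurs $n$ times, which cancels the factor $1/n$. The four feet are distinct, so between the two chords $J$ acts through its kernel off the diagonal, given by Lemma \ref{l:J}. Reversing a chord transposes the product $F_nJ\cdots JF_1$, because $F$ and $J$ are symmetric. So the four paths give each term of $\Pi[\kappa]$ twice, and the sum is $\Theta^\rho$.

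By stationary phase, $\Theta$ is the product of a function which is $\cO(1)$ and an exponential $e^{i\lambda(T+\cO(h^\alpha))}$ with real phase. It is therefore singular only at $t=T$, and $\Theta^\rho\equiv\Theta$. Integration in $\theta$ completes the proof.
\end{proof}

\section{Proof of Theorem \ref{theorem1}}\label{s:one}

The potential enters $\Theta^V$ through $k_V$, but also through the functionals $\cG_\gamma^V$, where its effect can be much larger. We separate the two effects by using many chords. There is one equation for each pair of chords, and only a fixed number of unknowns for each chord.

Write $\Pi=\Pi[k]$, and let $\Pi_W$ be the derivative of $\Pi[k+\epsilon k_W]$ at $\epsilon=0$. For pairs $e_1,\dots,e_n$, consider the linear system
\begin{equation}\label{lin}
\vartheta\,\Pi_W(e_i,e_j)+D_i\Pi(\cdot,e_j)+D_j\Pi(e_i,\cdot)=0,\qquad i\ne j .
\end{equation}
The unknowns are a number $\vartheta$ and distributions $D_i$ of order at most two supported at $e_i$.

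\begin{lemma}\label{l:rigid}
Assume {\rm(A3)} and {\rm(A4)}, and let $W\in C_c^\infty(K)$ be real and not identically zero. Then there are $n\ge3$ normal chords, with pairs of feet $e_1,\dots,e_n$, for which \eqref{lin} has no nonzero solution in which the $D_i$ are distributions on $\Gamma\times\Gamma$.
\end{lemma}

\begin{proof}
The coefficients are real, so we consider real solutions. We first let the points be arbitrary and allow distributions on $\bR^d\times\bR^d$. Let $\mathcal C_n$ be the connected open set of all $\mathbf e=(e_1,\dots,e_n)$ made of $2n$ distinct points of $\bR^d\setminus K$. Let $\mathcal K(\mathbf e)$ be the space of solutions of \eqref{lin}. The coefficients are analytic on $\mathcal C_n$. So $\dim\mathcal K(\mathbf e)$ equals its minimum $d_n$ outside the zero set of a nonzero analytic function.

By \eqref{mobius}, each M\"obius field $Z$ gives a solution with $\vartheta=0$, namely
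$$D_e^Z=Z(x)\cdot\nabla_x+Z(y)\cdot\nabla_y+p\,\psi_Z(x)+p\,\psi_Z(y)\qquad\text{at }e=(x,y).$$
Steps 1 and 2 show that $d_n\le n_0$ for large $n$.

\emph{Step 1.} For each $l=0,1,2$ the derivatives of order $l$ of $|x|^{-p}$ are linearly independent and homogeneous of degree $-p-l$. For $l=2$ this uses $p\ne d-2$. Let $D$ be a distribution of order at most two at $e$. By analytic continuation in $e'$ and comparison of the singularities at $x'=x$, we obtain
\begin{equation}\label{tri}
D\Pi(\cdot,e')=0\text{ for all }e'\text{ in an open set}\quad\Longrightarrow\quad D=0 .
\end{equation}
Let $l_0$ be the dimension of the space of such $D$. It follows that for almost every $(e,e_1,\dots,e_{l_0})$ the numbers $D\Pi(\cdot,e_j)$, $j\le l_0$, determine $D$. Hence for $n\ge l_0$ the restriction map $\mathcal K(\mathbf e,e)\to\mathcal K(\mathbf e)$ is almost always injective. So $d_n$ is eventually constant.

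Take $n\ge\max(l_0,n_0)$ in the range where $d_n$ is constant. By Fubini's theorem we can fix $\mathbf e\in\mathcal C_n$ so that, for almost all $e,e'$, each element of $\mathcal K(\mathbf e)$ extends uniquely to $\mathcal K(\mathbf e,e)$ and to $\mathcal K(\mathbf e,e,e')$. Fix one such element $(\vartheta,D_1,\dots,D_n)$. By Cramer's rule, the distribution $D_e$ in its extension depends analytically on $e$ in some product $B_1\times B_2$ of disjoint closed balls. By continuity,
\begin{equation}\label{fe}
\vartheta\,\Pi_W(e,e')+(D_e+D_{e'})\Pi(e,e')=0
\end{equation}
for all $e,e'\in B_1\times B_2$ with $x\ne x'$ and $y\ne y'$.

\emph{Step 2.} In \eqref{fe} fix $y\ne y'$ and let $x'\to x$. Only the terms containing $k(x,x')$ or its derivatives are unbounded.

Let $q^{il}(x,y)$ be the symmetric coefficient of $\partial_{x_i}\partial_{x_l}$ in $D_e$. The terms of order $|x-x'|^{-p-2}$ give $q^{il}(x,y)+q^{il}(x,y')=0$, so $q^{il}=0$. In the same way $D_e$ has no second derivatives in $y$.

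Let $b^i$ and $c^{il}$ be the coefficients of $\partial_{x_i}$ and $\partial_{x_i}\partial_{y_l}$. The terms of order $|x-x'|^{-p-1}$ give
$$\big(b^i(x,y)-b^i(x,y')\big)k(y,y')+\sum_l\big(c^{il}(x,y)+c^{il}(x,y')\big)\partial_{y_l}k(y,y')=0 .$$
Letting $y'\to y$ we find $c^{il}=0$, and then $b^i$ does not depend on $y$. The same argument applies with $x$ and $y$ interchanged. Thus
$$D_e=Z_1(x)\cdot\nabla_x+Z_2(y)\cdot\nabla_y+p\,\phi(x,y).$$

Now divide \eqref{fe} by $p\,k(x,x')k(y,y')$, and let $x'\to x$ along a unit vector $\omega$. With $\psi(y)=\phi(x,y)-\frac12\omega\cdot\nabla Z_1(x)\omega$, the result is
\begin{equation}\label{trap}
\frac{(Z_2(y)-Z_2(y'))\cdot(y-y')}{|y-y'|^2}=\psi(y)+\psi(y')+\frac\vartheta p\,k_W(y,y')\,|y-y'|^p .
\end{equation}
On any line, let $\beta(t)$ be the component of $Z_2$ along the line, as a function of arc length. Since $p>2$, Taylor expansion of \eqref{trap} at $y'=y$ gives $\beta'=2\psi$ and then $\beta'''=0$. But then \eqref{trap} holds without its last term. Hence $\vartheta k_W=0$ on $B_2\times B_2$.

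For fixed $y'\in B_2$ let $\varphi=Wk(\cdot,y')$. Then $(-\Delta)^s\varphi=-\mathcal A\,k_W(\cdot,y')$ on $B_2$. By \cite[Theorem 1.2]{GSU}, a function $\varphi\in L^2(\bR^d)$ is zero if both $\varphi$ and $(-\Delta)^s\varphi$ vanish on an open set. As $W\ne0$, we conclude that $\vartheta=0$.

The function $\psi$ is affine on every line, hence affine. Subtract from $Z_2$ a M\"obius field with this $\psi$. By \eqref{trap} what is left is an infinitesimal isometry. So $Z_2$ is a M\"obius field, and so is $Z_1$, and $\phi(x,y)=\psi_{Z_1}(x)+\psi_{Z_2}(y)$.

Now $D_e+D_{e'}$ annihilates $k(x,x')k(y,y')$, and therefore also $k(x,y')k(y,x')$. Put $e'=e$ in the latter identity and use \eqref{mobius} for $Z_2$. For $Z=Z_1-Z_2$ we get
$$Z(x)\cdot(x-y)=\psi_Z(x)|x-y|^2,\qquad x\in B_1,\ y\in B_2 .$$
As an identity in $y$ this forces $Z=0$. Thus $D_e=D_e^{Z_1}$ on $B_1\times B_2$, and \eqref{tri} gives $D_i=D_{e_i}^{Z_1}$ for every $i$. This proves $d_n\le n_0$.

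\emph{Step 3.} Let $\mathcal Q$ be a nonzero analytic function on $\mathcal C_n$ such that $\dim\mathcal K\le n_0$ wherever $\mathcal Q\ne0$. Start from a configuration with $\mathcal Q\ne0$ which does not contain $x_*$. As a function of any one of the $2n$ points, $\mathcal Q$ is analytic and not identically zero on a connected open set containing $x_*$. By (A4) we can therefore move the points into $X$, one at a time, keeping $\mathcal Q\ne0$. By (A4) again, $\mathcal Q\ne0$ at the feet $\mathbf e$ of $n$ normal chords.

By (A3), the solutions $D^Z$ span a space of dimension $n_0$ there, so they exhaust $\mathcal K(\mathbf e)$. If all $D^Z_{e_i}$ are distributions on $\Gamma\times\Gamma$, then $Z$ is tangent to $\Gamma$ at all the feet, and $Z=0$ by (A3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem1}]
Suppose that $W=V-V'\ne0$. Take the chords $\gamma_1,\dots,\gamma_n$ of Lemma \ref{l:rigid}, and take $T_0$ larger than the sum of their lengths.

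By \eqref{hyp} and the Weyl law, $\mu_j(V)-\mu_j(V')=O(\mu_j^{1-\alpha-6d})$, and there are $O(\lambda^d)$ indices with $\mu_j\le2\lambda$. So the left side in Theorem \ref{trace} is $O(h^{5d+\alpha-1})$. Since $4d>2+3\alpha$, this is $o(h^{d+1+4\alpha})$. Put $\cG_i=\cG^V_{\gamma_i}/c^{V'}_{\gamma_i}$ and $\cG_i'=\cG^{V'}_{\gamma_i}/c^{V'}_{\gamma_i}$. Dividing by $c_{\gamma_i}^{V'}c_{\gamma_j}^{V'}$, which has size $h^{d+1+2\alpha}$, we get
\begin{equation}\label{eqs}
(\cG_i\otimes\cG_j)\Pi[\kappa_V]-(\cG_i'\otimes\cG_j')\Pi[\kappa_{V'}]=o(h^{2\alpha}),\qquad i\ne j .
\end{equation}

Let $\varrho_i=c^V_{\gamma_i}/c^{V'}_{\gamma_i}$. Since $\Pi>0$, the leading term of \eqref{eqs} gives $\varrho_i\varrho_j\to1$. As $n\ge3$, along some sequence $\lambda\to\infty$ all $\varrho_i$ tend to $1$ or all tend to $-1$. Changing the signs of all $\cG_i$ does not affect \eqref{eqs}, so we may assume the first case. Then $\cG_i$ and $\cG_i'$ both tend to evaluation at $e_i$.

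In local coordinates on $\Gamma\times\Gamma$, define a distribution of order at most two at $e_i$ by
$$D_i\varphi=\Big[(\varrho_i-1)\varphi+(e^V_{\gamma_i}-e^{V'}_{\gamma_i})\cdot\nabla\varphi+h\,(Q^V_{\gamma_i}-Q^{V'}_{\gamma_i})\varphi\Big](e_i).$$
The last term is $O(h^{1+\alpha-})$. So $\delta_i=|\varrho_i-1|+|e^V_{\gamma_i}-e^{V'}_{\gamma_i}|$ satisfies $\delta_i\le C|D_i|+O(h^{1+\alpha-})$. By \eqref{stat}, and because $\alpha<2$,
$$\cG_i-\cG_i'-D_i=O\big((h^\alpha+h^{1-})\delta_i+h^{1+2\alpha-}+h^{2+\alpha-}\big)=o(|D_i|+h^{2\alpha}).$$
Put $\vartheta=-\mathcal Ah^{2\alpha}$. By \eqref{kappa}, the equations \eqref{eqs} now read
$$\vartheta\,\Pi_W(e_i,e_j)+D_i\Pi(\cdot,e_j)+D_j\Pi(e_i,\cdot)=o\big(|\vartheta|+\max_l|D_l|\big).$$
By Lemma \ref{l:rigid}, the left sides define an injective linear map of $(\vartheta,D_1,\dots,D_n)$. This map acts on a finite dimensional space and does not depend on $h$. Since $\vartheta\ne0$, we have a contradiction.
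\end{proof}

\begin{remark}
The argument has no counterpart for $\alpha=2$, where there are no jumps and the term $k_V$ is absent. Compact support of the potentials is used to keep glancing rays out of the trace difference, and to make $k_W$ analytic across $\Gamma$. We do not treat potentials which are only smooth up to the boundary.
\end{remark}

\section{Proof of Theorem \ref{theorem2}}\label{s:gen}

\emph{Step 1. Conditions {\rm(A1)--(A3)}.} Near each of its points, $\Gamma$ is a graph over a coordinate hyperplane. We describe its $2$-jet by the position of the point and the gradient and Hessian of the graph. Consider the jets at $l$ distinct points of $\Gamma$. These points have $l(d-1)$ degrees of freedom, and there are only countably many algebraic varieties defined over $\mathbb Q$. By the multijet transversality theorem \cite[Chapter II, Theorem 4.13]{GG}, for a residual set of domains the jets avoid all such varieties of codimension greater than $l(d-1)$, for every $l$. The transcendence degree of their coordinates is then at least the number of coordinates minus $l(d-1)$. Fix such a domain.

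Take finitely many normal chords and periodic billiard paths, with $l$ distinct vertices in all. By the law of reflection, the $l(d-1)$ gradient coordinates are algebraic over the positions. Therefore \emph{the positions and the Hessian entries at these vertices are algebraically independent over $\mathbb Q$}. In particular, a rational expression over $\mathbb Q$ in the coordinates and mutual distances of the vertices can vanish only if it vanishes for all configurations of $l$ distinct points.

Suppose a vertex $x$ occurs with two different sets of neighbors $\{y,y'\}$ and $\{y_1,y_1'\}$, where $y=y'$ at a foot. We may assume $y\notin\{y_1,y'_1\}$. The two angle bisectors at $x$ are parallel. This relation is not an identity, as one sees by moving $y$, so it cannot hold. Hence a chord, or a primitive periodic path without normal reflections, visits each of its vertices once. Also, different ones have no common vertex.

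Their lengths are thus nonconstant functions of disjoint sets of variables, which gives (A2). In the second derivative of the length of a chord, the Hessian of $\Gamma$ at each vertex enters the corresponding diagonal block with a nonzero factor. So the determinant is a nonzero polynomial in these Hessians, which gives (A1). Finally, let $Z_1,\dots,Z_{n_0}$ be a basis of M\"obius fields with rational coefficients. Let $x^i_0,x^i_1$ be the first two vertices of the $i$-th of $n_0$ chords. The polynomial $\det[Z_l(x_0^i)\cdot(x_0^i-x_1^i)]$ is not identically zero, which gives (A3).

\emph{Step 2. The diameter.} A diameter of $\Omega$ is a normal chord, so by (A2) it is unique. Let $x_*,y_*$ be its ends and $\ell$ its length. The points $\mathbf x=(x_*,0)$ and $\mathbf y=(y_*,0)$ are fixed by $\mathcal B^2$.

Let $M_1+I$ and $M_2+I$ be $\ell$ times the second fundamental forms at $x_*$ and $y_*$. In tangent coordinates, the quadratic part of $\ell-|x-y|$ is
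$$(2\ell)^{-1}(x\cdot M_1x+2x\cdot y+y\cdot M_2y).$$
It is positive definite by maximality and (A1). So the eigenvalues $w_i$ of $M_2M_1$ are real and greater than one. The linearized law of reflection, for successive vertices near $x_*$, is $x_{n+1}+2x_n+x_{n-1}=4M_2M_1x_n$. Hence $\mathbf x$ is hyperbolic, with multipliers $\Lambda_i^{\pm1}$, where $\Lambda_i>1$ and $\Lambda_i+2+\Lambda_i^{-1}=4w_i$. By Step 1, the coefficients of the characteristic polynomial of $M_2M_1$ are algebraically independent. So are $\Lambda_1,\dots,\Lambda_{d-1}$.

The map $(x,\xi)\mapsto(x,-\xi)$ conjugates $\mathcal B$ to its inverse and fixes the zero section $\mathcal Z$ pointwise. It follows that $\mathcal Z$ is transversal at $\mathbf x$ to the stable manifold $\mathcal W^s(\mathbf x)$.

By Sternberg's theorem, the unstable manifold $\mathcal W^u(\mathbf x)$ has smooth coordinates $u_i$ in which $\mathcal B^2$ is $u_i\mapsto\Lambda_iu_i$. They are unique up to scaling. Only finitely many nonresonance conditions are involved, so these coordinates exist for all nearby domains and depend continuously on the domain \cite{CFL}. The following property is therefore open.
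\begin{itemize}
\item[(H)] $\mathcal W^u(\mathbf x)$ meets $\mathcal W^s(\mathbf y)$ transversally at a point where all $u_i\ne0$.
\end{itemize}

\emph{Step 3. Property {\rm(H)} is dense.} We minimize
$$\mathcal I=\sum_{i\in\mathbb Z}(\ell-|x_{i+1}-x_i|)$$
over the sequences in $\Gamma$ for which $(x_{2i},x_{2i+1})$ tends to $(x_*,y_*)$ at $-\infty$ and to $(y_*,x_*)$ at $+\infty$. Shift the members of a minimizing sequence so that $0$ is the first even index with $|x_i-x_*|\ge\ell/2$, and take a pointwise limit. It has $0<\mathcal I\le\inf\mathcal I$ and the right behavior at $-\infty$. At $+\infty$ the pairs tend to $(y_*,x_*)$ or to $(x_*,y_*)$. In the second case, replace the part of the minimizing sequences before a large even index by $\dots,x_*,y_*$. This lowers $\mathcal I$ by a fixed amount, which is impossible. So the limit is a minimizer. Consecutive points of a minimizer are distinct, since otherwise moving one of them would lower $\mathcal I$ to first order. Hence every minimizer is a billiard path, and it gives a point of $\mathcal W^u(\mathbf x)\cap\mathcal W^s(\mathbf y)$.

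All vertices of a minimizer are distinct. Indeed, suppose $x_i=x_j$ with $i<j$. If $j-i$ is even, deleting the loop lowers $\mathcal I$. If $j-i$ is odd, the two sequences
$$\dots,x_{j-1},x_j,x_{i-1},x_{i-2},\dots\qquad\text{and}\qquad\dots,x_{j+2},x_{j+1},x_i,x_{i+1},\dots$$
have the required limits, and their values of $\mathcal I$ add up to twice the minimum. So the first is a billiard path, and it must coincide with the original one. Then $x_{j+l}=x_{i-l}$ for all $l\in\mathbb Z$, which makes two consecutive vertices equal.

We can thus perturb $\Gamma$ near two consecutive vertices without touching the other vertices or the diameter. First we increase the second fundamental form slightly at both, keeping the points and normals. The second variation of $\mathcal I$ on square summable sequences was nonnegative. It now gains a positive definite form in the variations of these two vertices. An element of its kernel must vanish at both, and hence everywhere by the linearized law of reflection. This kernel is the intersection of the tangent spaces of $\mathcal W^u(\mathbf x)$ and $\mathcal W^s(\mathbf y)$, so the two manifolds now meet transversally.

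Next we tilt the normals at the two vertices. The first tilt moves the next point of impact in any direction, and the second does the same for the outgoing ray. So the tilts move $\mathcal W^u(\mathbf x)$ submersively relative to $\mathcal W^s(\mathbf y)$. The sets $\{u_i=0\}$ have dimension $d-2$, and $\mathcal W^s(\mathbf y)$ has codimension $d-1$. By Sard's theorem, for almost every small tilt the transversal intersection point lies on none of these sets. Thus (H) holds on an open dense set of domains.

On this set $x_*$ depends locally continuously on the domain. Write $\Gamma$ near $x_*$ as a graph over a coordinate hyperplane. For each $C$, consider the domains for which the Taylor coefficients of the graph at $x_*$ of every order $l$ are at most $C^{l+1}$ in absolute value. They form a closed set. It has no interior, because a derivative of high order can be changed at will by a small perturbation which does not move the diameter. So the Taylor series at $x_*$ diverges for a residual set of domains.

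\emph{Step 4. Condition {\rm(A4)}.} Let $\Omega$ be as in Step 1, with (H) and with a divergent Taylor series at $x_*$. A smooth map is smoothly conjugate near a hyperbolic fixed point to any smooth realization of its formal normal form; this is the theorem of Sternberg and Chen \cite[\S6.6]{KH}. The $\Lambda_i$ are multiplicatively independent. So there are coordinates $(u,u')$ near $\mathbf x$ in which $\mathcal B^2$ is
\begin{equation}\label{nf}
u_i\mapsto\Lambda_iu_i\big(1+O(|u||u'|)\big),\qquad u_i'\mapsto\Lambda_i^{-1}u_i'\big(1+O(|u||u'|)\big).
\end{equation}
The $u_i$ are coordinates on $\mathcal Z$, which we identify with $\Gamma$.

By (H), a small disc $\mathcal D\subset\mathcal W^s(\mathbf y)$ crosses $\{u'=0\}$ transversally at a point $(u^*,0)$ with all $u_i^*\ne0$. By the inclination lemma \cite[\S6.2]{KH}, pieces of $\mathcal B^{-2n}\mathcal D$ converge in $C^1$ to $\{u=0\}$. So for large $n$ they meet $\mathcal Z$ transversally at points $x^{(n)}\to x_*$. During the $n$ steps from $x^{(n)}$ to $\mathcal D$ we have $|u||u'|\le Ce^{-cn}$. Hence \eqref{nf} gives
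\begin{equation}\label{seq}
u_i(x^{(n)})=\Lambda_i^{-n}u_i^*\,(1+o(1)).
\end{equation}
Let $X$ be a tail of the sequence $x^{(n)}$.

Let $x\ne y$ be in $X$, with small disjoint neighborhoods $\mathcal Z_x,\mathcal Z_y$ in $\mathcal Z$. By the inclination lemma, pieces of $\mathcal B^{2n}\mathcal Z_x$ converge to the local unstable manifold of $\mathbf y$. By reversibility, pieces of $\mathcal B^{-2n}\mathcal Z_y$ converge to its local stable manifold. So the two meet for large $n$. This gives a billiard path which starts normally in $\mathcal Z_x$ and ends normally in $\mathcal Z_y$. It runs back and forth along one normal chord, and its two distinct ends are the feet of that chord. This is the first property in (A4).

Suppose a smooth function on $\Gamma$ has a nonzero Taylor series at $x_*$. Among its monomials $u^\beta$, exactly one has the smallest value of $\Lambda^\beta$. By \eqref{seq} this monomial dominates along $X$, so the function has only finitely many zeros in $X$.

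Now let $\varphi$ be analytic near $x_*$ in $\bR^d$, not identically zero, and zero at all but finitely many points of $X$. Then $\varphi|_\Gamma$ vanishes to infinite order at $x_*$. So the Taylor series $x_d=\hat g(x_1,\dots,x_{d-1})$ of the graph is a formal solution of $\varphi=0$. By Artin's theorem \cite{Ar}, a formal solution of an analytic equation agrees to any given order with a convergent solution. There are only finitely many formal solutions, since each gives a prime factor of $\varphi$ in the ring of formal power series. Hence $\hat g$ converges, which is a contradiction. This proves (A4) and Theorem \ref{theorem2}.\qed

\end{document}
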